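\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Gal}{\operatorname{Gal}}

\title{The classification of isospectral rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs of complex rational maps, not both Latt\`es, with the same multiplier spectrum. Pakovich asked, and Ji and Xie conjectured, that such maps are always related by a chain of moves $V\circ U\mapsto U\circ V$. We prove this for polynomials and in all even degrees. In general it is false: there are exactly three further constructions, one dihedral and two icosahedral, and the first counterexample has degree $7$. We also prove the conjecture of Ji and Xie that the moduli of the multipliers determine a generic rational map up to conjugacy and complex conjugation.
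\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\C(z)$ have degree $d\ge2$, and write $f^n$ for its $n$-th iterate. The \emph{multiplier spectrum} of $f$ records, for each $n\geq1$, the multiset of multipliers of $f^n$ at its $d^n+1$ fixed points. Maps with the same multiplier spectrum are \emph{isospectral}. Keeping only the moduli of the multipliers gives the \emph{length spectrum}. The basic question is to what extent these data determine $f$ in the moduli space $\mathcal M_d$ of conjugacy classes.

Two sources of isospectral maps are known. One is the Latt\`es maps. The other is the \emph{equivalence} $\sim$ generated by the moves $V\circ U\sim U\circ V$, where $U,V$ are nonconstant rational maps. Conjugate maps are equivalent. A map equivalent to an indecomposable one, for instance to one of prime degree, is conjugate to it. Pakovich \cite[Problem 3.1]{P1} asked whether isospectral maps are always Latt\`es or equivalent, and Ji and Xie \cite[\S1]{JX2} conjectured that they are.

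\subsection*{Previous results}
For polynomials, the fibres of the period one spectrum were counted by Fujimura and Sugiyama; see \cite{Sg} and its references. McMullen \cite{Mc} proved that, outside the flexible Latt\`es family, the multiplier spectrum determines $f$ up to finitely many choices. Ji and Xie \cite{JX1} proved the same for the length spectrum.

In \cite{JX2} they showed that the multiplier spectrum is generically injective, and conjectured that the length spectrum is generically injective up to complex conjugation. Multipliers of periods one and two already determine a generic map, by Huguin \cite{H2} for polynomials and Zhang \cite{Z2} for rational maps. Both conjectures above are listed as open in \cite{Z2}.

Beyond the generic case, Zhang \cite{Z1} proved that, apart from isolated exceptions, isospectral polynomials are intertwined (see below). A similar statement for rational maps is announced in \cite{JX2}. Ji, Xie and Zhang \cite{JXZ} proved that polynomials over $\overline\Q$ of the same degree, with disconnected Julia sets and equal Lyapunov exponents, are intertwined up to complex conjugation. Being intertwined is weaker than being equivalent, and does not imply isospectrality.

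\subsection*{New results}
A rational map $F$ \emph{normalizes} a finite M\"obius group $H$ if $F\circ H=H\circ F$. It then induces a rational map $F/H$ of the same degree on $\PP/H\cong\PP$.

\begin{mainthm}\label{A}
Let $f,g$ be rational maps of degree $d\ge2$, not both Latt\`es. They are isospectral if and only if either $f\sim g$ or, after possibly exchanging $f$ and $g$, we have $f\sim F_1/H$ and $g\sim F_2/H$ for data of one of the following types.
\begin{enumerate}
\item[(I)] $H=\{z,1/z\}$, $F_1=F$ and $F_2=-F$. Here $F$ commutes with $-z$ and $1/z$, and satisfies $F\sim-F$, $1/F\sim-1/F$ and $F'(1)=0$.
\item[(II)] $H$ is a subgroup of order $4$ of an icosahedral group $G$, $F_1=\tau\circ F$ and $F_2=\tau^{-1}\circ F$. Here $\tau\in N_G(H)$ has order $3$, and $F$ commutes with every element of $G$.
\item[(III)] $H$ is a subgroup of order $5$ of an icosahedral group $G$, $F_1=F$ and $F_2=\tau\circ F$. Here $\tau\in N_G(H)$ has order $2$, $F$ normalizes $G$, and $F\circ\gamma=\gamma^2\circ F$ for $\gamma\in H$.
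\end{enumerate}
In particular, if $f$ and $g$ are isospectral, then $f^2\sim g^2$ or $f^3\sim g^3$.
\end{mainthm}

\begin{mainthm}\label{B}
\begin{enumerate}
\item Two polynomials are isospectral if and only if they are equivalent. In particular, a polynomial of prime degree is determined up to conjugacy by its multiplier spectrum.
\item The Pakovich--Ji--Xie conjecture holds for rational maps of even degree and of degree less than $7$.
\item It fails in degree $7$: the maps
\[
f(w)=w^2\Big(\frac{w-7}{7w+1}\Big)^5\qquad\text{and}\qquad g(w)=-\frac1{f(w)}
\]
are isospectral, not equivalent, and not Latt\`es. Each of the types {\rm(I)--(III)} contains counterexamples.
\end{enumerate}
\end{mainthm}

A \emph{periodic curve} for $(f,g)$ is an irreducible curve in $\PP\times\PP$ which is periodic under $f\times g$ and is not a horizontal or vertical line. If one exists, $f$ and $g$ are \emph{intertwined}. A bar denotes complex conjugation.

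\begin{mainthm}\label{C}
Let $f,g$ have degree $d\geq 2$ and the same length spectrum.
\begin{enumerate}
\item If $f$ and $g$ are polynomials, then $f\sim g$ or $f\sim\bar g$.
\item There is a proper Zariski closed set $E_d\subset\mathcal M_d$, defined over $\mathbb R$ and depending only on $d$, such that if $[f]\notin E_d$, then $f$ is conjugate to $g$ or to $\bar g$.
\end{enumerate}
\end{mainthm}

The main step is to show that almost all coincidences between multipliers have a geometric cause. An \emph{$n$-cycle} $O$ is a periodic orbit of exact period $n$, and $\lambda(O)$ is its multiplier. There are about $d^n/n$ of them. A cycle $O$ of $f$ and a cycle $O'$ of $g$ are \emph{linked} if $O\times O'$ meets a periodic curve for $(f,g)$. A map is \emph{exceptional} if it is Latt\`es or conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

\begin{mainthm}\label{D}
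Let $f,g$ have degree $d\geq2$, with $f$ non-exceptional. For each $n$, take a bijection $O\mapsto O'$ from some set of $n$-cycles of $f$ to some set of $n$-cycles of $g$.
\begin{enumerate}
\item If always $\lambda(O)=\lambda(O')$, then $O$ is linked to $O'$, with $O(d^{\,n-n^{1/4}})$ exceptions.
\item If always $|\lambda(O)|=|\lambda(O')|$, then $O$ is linked to $O'$ or to the cycle $\overline{O'}$ of $\bar g$, with $O(d^{\,n-n^{1/4}})$ exceptions.
\end{enumerate}
\end{mainthm}

\subsection*{Method and credits}
The logarithm of $|\lambda(O)|$ is a Birkhoff sum, whose variance over random $n$-cycles has order $n$ by a theorem of Zdunik. We show that, after a random Galois conjugation, the Birkhoff sums over unlinked cycles are asymptotically uncorrelated. So they cannot be equal. This gives Theorem \ref{D} (\S\S3--4).

We then realize intertwined maps as quotients of a single system by finite M\"obius groups (\S5). Theorem \ref{D} forces a Gassmann condition on these quotients, which we solve (\S6). Thus Theorem \ref{A} is a dynamical form of Sunada's construction \cite{Su}, together with its converse.

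Arithmetic equidistribution was applied to multipliers by Huguin \cite{H1}. Quantitative equidistribution theorems are due to Favre and Rivera-Letelier \cite{FRL} and Yap \cite{Y}. We prove the version we need, using dynamical determinants as in \cite{BR} and the Fekete point technique of \cite{LO}. Section 5 is close in content to results of Medvedev--Scanlon \cite{MS} and Pakovich \cite{P2,P3}, and uses difference fields as in \cite{CH}.

\section{Standard facts}

\noindent\textbf{(F1)} A map is exceptional if and only if it is postcritically finite with parabolic orbifold. So exceptionality is unaffected by applying a field embedding to the coefficients. It is also unaffected by iteration, and by semiconjugacy in either direction; see \cite{Mi} and \cite[\S2.4]{P2}. If a self-map of a compact Riemann surface is semiconjugate onto a non-exceptional map, then the surface has genus $0$: the genus is at most $1$, and genus $1$ would give a Latt\`es map. Hence a map intertwined with a non-exceptional map is non-exceptional.

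\smallskip\noindent\textbf{(F2)} A rational map of degree at least $2$ has finitely many non-repelling cycles, and the multiplicities of the fixed points of its iterates are bounded. If $f,g$ are isospectral, induction on $n$ gives a bijection between their repelling $n$-cycles which preserves $\lambda$. If they have the same length spectrum, it gives one which preserves $|\lambda|$.

\smallskip\noindent\textbf{(F3)} The map $U$ sends the $n$-cycles of $V\circ U$ bijectively onto those of $U\circ V$ and preserves multipliers. If $O$ is linked to $O'$, then so is $U(O)$. In particular, equivalent maps are isospectral.

\smallskip\noindent\textbf{(F4)} Let $\mu_f$ be the measure of maximal entropy. It is the limit of $d^{-j}(f^j)^*\delta_a$ for every $a$ with infinite backward orbit. Discs of radius $r$ have measure $O(r^\alpha)$ for some $\alpha>0$. Let $\Lambda=d^{-1}f_*$, the adjoint of composition with $f$ in $L^2(\mu_f)$. If $A$ is quasi-subharmonic with mean zero, then $\|\Lambda^jA\|_{L^2(\mu_f)}=O(d^{-j})$. See \cite[\S1]{DS}.

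\smallskip\noindent\textbf{(F5)} Let $\|f'\|$ be the spherical derivative, and $A=\log\|f'\|-\int\log\|f'\|\,d\mu_f$. Zdunik's theorem (\cite{Zd}, see also \cite{PUZ}) says that if $A=w\circ f-w$ with $w\in L^2(\mu_f)$, then $f$ is exceptional. Consequently
\[
v(f):=\int A^2\,d\mu_f+2\sum_{j\ge1}\int A\cdot(A\circ f^j)\,d\mu_f>0\qquad\text{for non-exceptional }f.
\]
Indeed, by (F4) the series converges absolutely and $w=\sum_{j\ge1}\Lambda^jA$ lies in $L^2$. The function $M=A+w-w\circ f$ satisfies $\Lambda M=0$, so the functions $M\circ f^j$ are orthogonal. Thus $v(f)=\lim\frac1n\|\sum_{j<n}A\circ f^j\|_2^2=\|M\|_2^2$.

\smallskip\noindent\textbf{(F6)} If $B$ is non-exceptional, there are finitely many rational maps $X_a$ such that every nonconstant rational map commuting with $B$ has the form $X_a\circ B^m$ with $m\ge0$ \cite[Theorem 1.2]{P2}.

\section{Equidistribution with a rate}

Let $k\subset\C$ be the algebraic closure of $\Q(t)$, where $t=(t_1,t_2,\dots)$ is a finite, possibly empty, tuple of algebraically independent numbers. Let $\cO$ be the integral closure of $\Z[t]$ in $k$.

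Define a \emph{random embedding} $\sigma:k\to\C$ as follows. Choose the $\sigma(t_i)$ independently and uniformly on the unit circle; almost surely they are algebraically independent. Then extend $\sigma$ uniformly at each step of a tower of finite extensions exhausting $k$. For $a\in\cO$, the number $|\sigma a|$ is bounded independently of $\sigma$. Moreover
\begin{equation}\label{mahler}
\E_\sigma\log|\sigma a|\ge0\qquad(0\ne a\in\cO),
\end{equation}
since the left side is a positive multiple of the logarithmic Mahler measure of the norm of $a$, a nonzero element of $\Z[t]$.

We use the chordal distance $\rho$ on $\PP$, and $\operatorname{dist}^2=\rho^2+\rho^2$ on $\PP\times\PP$. For probability measures, put $d_W(\nu,\nu')=\sup\{\int\phi\,d(\nu-\nu'):\Lip\phi\le1\}$.

\begin{prop}\label{equi}
Let $f_1,f_2\in k(z)$ have degree $d\geq2$. There is a constant $c$ with the following property. Let $D=d^l$ with $l\ge1$. Let $\nu$ be a finitely supported probability measure on the preperiodic points of $f_1\times f_2$. Suppose that $\nu(Y)\le\eta<1$ for every, possibly reducible, curve $Y$ of bidegree $(D-1,D-1)$. Then there is a probability measure $\nu'$ on the support of $\nu$, with total variation norm $\|\nu-\nu'\|\le2\eta$, such that
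\[
\E_\sigma\, d_W\big(\sigma_*\nu',\ \mu_{f_1^\sigma}\otimes\mu_{f_2^\sigma}\big)\le cD^{-1/5}.
\]
\end{prop}

\begin{proof}
The letter $c$ denotes constants depending only on $f_1,f_2$ and $t$. In Steps 1 and 2, $f$ is either of the two maps.

\emph{Step 1: lifts and a basis.} Let $F=(P,Q)$ be a homogeneous lift of $f$. There are forms $U_i,V_i$ of degree $d-1$ with $X_i^{2d-1}=U_iP+V_iQ$ for $i=1,2$. After dividing $F$ by a nonzero element of $\Z[t]$, we may assume that $U_i,V_i$ have coefficients in $\cO$. For every valuation ring of $k$ containing $\cO$, the associated maximum norm then satisfies $\|F(X)\|\ge\|X\|^d$. Hence every $F$-preperiodic vector lies in $\cO^2$. By rescaling, every preperiodic point of $f$ has a nonzero $F$-preperiodic lift. We always use such lifts.

The same identities give $\|X\|^d\le c\|F^\sigma(X)\|$ for the Hermitian norm on $\C^2$, uniformly in $\sigma$. Let $\cK_\sigma$ be the zero set of the escape rate $\lim d^{-j}\log\|(F^\sigma)^j(X)\|$. It is a compact, forward invariant subset of $\C^2\setminus\{0\}$, contained in $\{\|X\|\le c\}$. It meets every line through $0$ and contains all nonzero preperiodic vectors.

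Write $F^i=(P_i,Q_i)$. Consider the $D$ forms of degree $D-1$
\[
b_e=\prod_{i=0}^{l-1}P_i^{e_i}Q_i^{d-1-e_i},\qquad 0\le e_i\le d-1 .
\]
They are a basis of the forms of that degree. Indeed, every form of degree at least $2d-1$ lies in the ideal $(P,Q)$. So a form of degree $dj-1$ is a sum of products of a form of degree $d-1$ and a form of degree $j-1$ in $(P,Q)$, and we can induct on $l$.

The $b_e$ take values in $\cO$ at preperiodic vectors, and $|b_e^\sigma|\le D^c$ on $\cK_\sigma$.

\emph{Step 2: localized interpolation.} Fix $\sigma$. Put $u=\lceil\sqrt D\rceil$ and $M=D+u$. Choose $A_1,\dots,A_M\in\cK_\sigma$ to maximize
\[
\big|\det(\text{monomials of degree $M-1$ evaluated at the }A_j)\big|\cdot\prod_j\|A_j\|^{-u}.
\]
Let $\ell_j$ be the forms of degree $M-1$ with $\ell_j(A_i)=\delta_{ij}$. By Cramer's rule and maximality, $|\ell_j(X)|\le(\|X\|/\|A_j\|)^u$ on $\cK_\sigma$.

Let $s$ be a form of degree $D-1$ and let $X\in\cK_\sigma$. Interpolate the form $Z\mapsto s(Z)\langle Z,X\rangle^u\|X\|^{-2u}$ at the $A_j$, and evaluate at $Z=X$. This gives
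\begin{equation}\label{interp}
s(X)=\sum_j\kappa(X,j)\,s(A_j),\qquad \kappa(X,j)=\ell_j(X)\langle A_j,X\rangle^u\|X\|^{-2u}.
\end{equation}
If $x,a_j\in\PP$ are the images of $X,A_j$, then
\[
|\kappa(X,j)|\le(1-\rho(x,a_j)^2)^{u/2}\le e^{-u\rho(x,a_j)^2/2}.
\]
Doing this for both maps gives a product grid of $M^2$ points in $\PP\times\PP$. Let $\alpha_\sigma$ be the uniform probability measure on the grid.

\emph{Step 3: free tuples.} Put $N=D^2$. Let $p=(p_1,\dots,p_N)$ be a tuple of preperiodic points of $f_1\times f_2$, with empirical measure $\delta_p$. Let $\Delta\in\cO$ be the determinant of the $N$ products $b_e(X)b'_{e'}(X')$ of the two bases, evaluated at the lifts of the $p_i$. Call $p$ \emph{free} if $\Delta\ne0$.

Apply \eqref{interp} in both variables and expand $\sigma\Delta$ by multilinearity. We obtain a sum over the injections $\pi$ from $\{1,\dots,N\}$ to the grid. There are at most $M^{2N}$ terms. Each is a product of factors $\kappa$ and of a determinant of modulus at most $N!\,D^{2cN}$. Hence
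\[
\frac1N\log|\sigma\Delta|\le c\log D-\frac u2\,\min_\pi\frac1N\sum_i\operatorname{dist}(\sigma p_i,\pi(i))^2 .
\]
The image of $\pi$ misses a fraction $1-N/M^2\le2u/D$ of the grid. So for free $p$,
\[
d_W(\sigma_*\delta_p,\alpha_\sigma)\le\Big(\frac2u\Big(c\log D-\frac1N\log|\sigma\Delta|\Big)\Big)^{1/2}+\frac{3u}D .
\]
By \eqref{mahler} and Jensen's inequality, the right side has expectation at most $cD^{-1/5}$. The measure $\alpha_\sigma$ does not depend on $p$. Therefore, if $\nu',\nu''$ are convex combinations of empirical measures of free tuples, then
\begin{equation}\label{two}
\E_\sigma\,d_W(\sigma_*\nu',\sigma_*\nu'')\le cD^{-1/5}.
\end{equation}

\emph{Step 4: sampling.} Suppose that $i\leq N$ and that $p_1,\dots,p_{i-1}$ impose independent conditions on forms of bidegree $(D-1,D-1)$. The points which impose no new condition lie on a curve of that bidegree, so they have $\nu$-mass at most $\eta$. Draw $p_i$ from $\nu$ conditioned to avoid them. This produces a random free tuple. Let $\nu'$ be the mean of its empirical measure. Then $\|\nu-\nu'\|\le2\eta$.

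To identify the limit, note that for probability measures on $\PP$,
\begin{equation}\label{SZ}
(\nu_1\otimes\nu_2)(Y)\le2D\epsilon\quad\text{if all atoms of $\nu_1$ and $\nu_2$ have mass at most }\epsilon.
\end{equation}
Take repelling periodic points $z_i$ of $f_i$, and let $\nu^{(j)}$ be the product of the two measures $d^{-j}(f_i^j)^*\delta_{z_i}$. By (F4) and \eqref{SZ}, we may sample from $\nu^{(j)}$ with $\eta_j\to0$. The resulting measures $\nu''_j$ satisfy $\sigma_*\nu_j''\to\mu_{f_1^\sigma}\otimes\mu_{f_2^\sigma}$ for every $\sigma$, again by (F4). Now apply \eqref{two} and Fatou's lemma.
\end{proof}

\section{Proof of Theorem \ref{D}}

\begin{prop}\label{indep}
Let $f_0,\dots,f_r$ have degree $d\geq2$, with $f_0$ non-exceptional. Let $a_0,\dots,a_r$ be integers with $a_0\ne0$. For each $n$, let $\cT_n$ be a set of tuples $(O_0,\dots,O_r)$, where $O_i$ is an $n$-cycle of $f_i$ with nonzero multiplier. Assume that:
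\begin{enumerate}
\item every coordinate projection is injective on $\cT_n$;
\item in every tuple, $O_0$ is linked to none of $O_1,\dots,O_r$;
\item in every tuple, $\prod_i\lambda(O_i)^{a_i}$ is a root of unity.
\end{enumerate}
Then $|\cT_n|<d^{\,n-n^{1/4}}$ for all large $n$.
\end{prop}

\begin{proof}
Suppose that the bound fails for infinitely many $n$, and consider only large such $n$. Put $l=\lceil n^{1/4}\rceil$ and $D=d^l$. A quantity is \emph{negligible} if it is $O(n^{-b})$ for every $b$.

Choose a tuple uniformly in $\cT_n$. Given the tuple, choose points $x_i\in O_i$ uniformly and independently. Write $\E$ for the corresponding expectation. By (1), each $x_i$ takes any given value with probability at most $d^{l-n}$.

\smallskip
\emph{Step 1. For $i\ge1$, the law $\nu$ of $(x_0,x_i)$ gives mass $O(l^2/n^2)$ to every curve $Y$ of bidegree $(D-1,D-1)$, uniformly in $Y$.}

The maps $\Phi_{a,b}=f_0^a\times f_i^b$ preserve $\nu$. Call an irreducible component $C$ of $Y$ \emph{heavy} if $\nu(C)>D^{-2}$. The other components have total mass at most $2/D$. A heavy component is not horizontal or vertical, and by (2) it is not periodic.

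Let $p,q\in[1,D]$ be the degrees of the two projections on a heavy component $C$. The corresponding degrees for $\Phi_{a,b}C$ are $d^ap/e$ and $d^bq/e$, for some integer $e\ge1$.

Suppose that $\Phi_{a,b}C=\Phi_{a',b'}C'$, where $C,C'$ are heavy and $0\le a,b,a',b'\le n$. Put $s=a-a'$ and $s'=b-b'$. Comparing the ratios of the two degrees gives $|s-s'|\le2l$. The curve $\Phi_{n,n}C=\Phi_{n-s,n-s'}C'$ differs from $C$, but contains every point of $C$ in the support of $\nu$. By B\'ezout's theorem,
\[
D^{-2}<\nu(C)\le d^{l-n}D^2(d^{n-s}+d^{n-s'}).
\]
So $\min(s,s')\le5l$, and hence $\max(s,s')\le7l$. By symmetry, $|s|,|s'|\le7l$.

Let $Y_0$ be the union of the heavy components. Let $a,b$ run through the multiples of $8l$ in $[0,n/4]$. We get $J$ curves $\Phi_{a,b}Y_0$, where $(n/32l)^2\le J\le n^2$. Each has mass at least $\nu(Y_0)$, and no two have a common component. Any two therefore meet in at most $2D^2d^{n/2}$ points. Hence
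\[
J\,\nu(Y_0)\le1+2J^2d^{3l-n/2}\le2 ,
\]
which proves Step 1.

\smallskip
\emph{Step 2: choice of an embedding.} Choose $k$ as in \S3, containing the coefficients of all the $f_i$. We apply Proposition \ref{equi} to three kinds of measures.
\begin{itemize}
\item The law of $(x_0,x_i)$ for $i\ge1$, with parameter $D$. Here $\eta=O(n^{-3/2})$ by Step 1.
\item The law of $(x_0,f_0^jx_0)$ for $l\le j\le n/2$, with parameter $D$. Since $d^j\geq D$, the graph of $f_0^j$ is not a component of any curve of bidegree $(D-1,D-1)$. It meets such a curve in at most $2Dd^j$ points. So we may take $\eta=2d^{2l-n/2}$.
\item The product of the law of $x_i$ with itself, with parameter $d^{\lfloor n/2\rfloor}$. By \eqref{SZ} we may take $\eta=2d^{l-n/2}$.
\end{itemize}
There are $O(n)$ such measures. For each, by Markov's inequality, the distance in Proposition \ref{equi} exceeds the power $-1/6$ of the parameter with probability $O(D^{-1/30})$. By the Borel--Cantelli lemma, there is a single $\sigma$ for which none of these events occurs once $n$ is large.

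Replace all maps and points by their images under this $\sigma$. Hypothesis (3) is preserved, and $f_0$ remains non-exceptional. Put $\mu_i=\mu_{f_i}$. For Lipschitz functions $\phi$, and $i,j$ in the ranges above, we now have
\begin{align}
\Big|\E\,\phi(x_0,x_i)-\int\phi\,d(\mu_0\otimes\mu_i)\Big|&\le O(n^{-3/2})\|\phi\|_\infty+D^{-1/6}\Lip\phi,\label{e1}\\
\Big|\E\,\phi(x_0,f_0^jx_0)-\int\phi\,d(\mu_0\otimes\mu_0)\Big|&\le D^{-1/6}(\|\phi\|_\infty+\Lip\phi),\label{e2}\\
\Big|\E\,\phi(x_i)-\int\phi\,d\mu_i\Big|&\le d^{-n/13}(\|\phi\|_\infty+\Lip\phi).\label{e3}
\end{align}
In \eqref{e3} the index $i=0$ is allowed.

\smallskip
\emph{Step 3: truncation.} Put $L=n^{1/5}$. Let $B_i$ be the function $\max(\log\|f_i'\|,-L)$ minus its $\mu_i$-mean. Then $\|B_i\|_\infty=O(L)$ and $\Lip B_i=O(e^L)$. By (F4), $\mu_i\{\|f_i'\|<e^{-s}\}$ decays exponentially in $s$. This has two consequences.

First, $\|B_0-A\|_{L^2(\mu_0)}$ is negligible, where $A$ is the function of (F5) for $f_0$. Second, applying \eqref{e3} to $\max(0,2-e^L\|f_i'\|)$ shows that $\|f_i'(x_i)\|<e^{-L}$ with negligible probability. So, outside an event of negligible probability, no point of any $O_i$ is affected by the truncation.

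Put $S_i=\sum_{x\in O_i}B_i(x)$. Outside that event, (3) shows that $\sum_ia_iS_i$ equals a constant of size $O(n)$ which does not depend on the tuple. Also $\E B_0(x_0)$ is negligible, by \eqref{e3}. Therefore
\begin{equation}\label{cov}
\sum_{i=0}^ra_i\,\E[B_0(x_0)S_i]\longrightarrow0 .
\end{equation}

\emph{Step 4: covariances.} For $i\ge1$, conditional independence and \eqref{e1} give
\[
\E[B_0(x_0)S_i]=n\,\E[B_0(x_0)B_i(x_i)]=O\big(n^{-1/2}L^2+nLe^LD^{-1/6}\big)\longrightarrow0 .
\]
For $i=0$ we have $\E[B_0(x_0)S_0]=\sum_{j=0}^{n-1}c_j$, where $c_j=\E[B_0(x_0)B_0(f_0^jx_0)]=c_{n-j}$.

If $l\le j\le n/2$, then $c_j$ is negligible by \eqref{e2}. If $j<l$, the function $B_0\cdot(B_0\circ f_0^j)$ has Lipschitz constant $e^{O(l)}$. So by \eqref{e3}, $c_j$ differs negligibly from $\int A\cdot(A\circ f_0^j)\,d\mu_0$. These estimates are uniform in $j$.

Thus $\E[B_0(x_0)S_0]\to v(f_0)$, and \eqref{cov} gives $a_0v(f_0)=0$. This contradicts (F5).
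\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For large $n$ all $n$-cycles are repelling. Part (1) is Proposition \ref{indep} for the unlinked pairs, with exponents $(1,-1)$.

For (2), consider the cycles $O$ linked neither to $O'$ nor to $\overline{O'}$. For those not linked to the cycle $\bar O$ of $\bar f$, apply the proposition to $(O,\bar O,O',\overline{O'})$ with exponents $(1,1,-1,-1)$.

Suppose instead that $O$ is linked to $\bar O$ by a curve $C$. For suitable $m$, the map $(f\times\bar f)^{mn}$ lifts to the normalization of $C$ and fixes a point above $O\times\bar O$. Let $\beta$ be its multiplier there, and let $e_1,e_2$ be the local degrees of the two projections. Then $\lambda(O)^m=\beta^{e_1}$ and $\overline{\lambda(O)}{}^m=\beta^{e_2}$. As $|\lambda(O)|>1$, we get $e_1=e_2$. So $\lambda(O)/\overline{\lambda(O)}$ is a root of unity. For these cycles, apply the proposition to $(O,O',\overline{O'})$ with exponents $(2,-1,-1)$.
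\end{proof}

\section{A common cover of intertwined maps}

\begin{lemma}\label{bound}
The finite M\"obius groups normalized by a non-exceptional map $F$ of degree $d$ all lie in one group of order at most $(4d)^3$.
\end{lemma}

\begin{proof}
They preserve the set consisting of the critical points and critical values of $F$. This set has at most $4d$ elements. It has at least three, since otherwise $F$ is conjugate to $z^{\pm d}$.
\end{proof}

Suppose that a map $R$ of degree at least $2$ normalizes a finite M\"obius group $G$. The semigroup $\Gamma^+=\bigcup_{j\ge0}GR^j$ of rational maps embeds in the group $\Gamma=G\rtimes\langle R\rangle$. Some power of $R$ is central in $\Gamma$. Also, all elements of $GR^j$ have $N$-th power $R^{jN}$ when $N$ is sufficiently divisible.

\begin{prop}\label{cover}
Let $f_1,\dots,f_r$ be non-exceptional maps of degree $d$, each intertwined with $f_1$. There are $G,R$ as above, an integer $j_0\geq1$, subgroups $H_i\subset G$, and maps $F_i\in GR^{j_0}$ normalizing $H_i$, with the following properties. Here $\theta_i:\PP\to\PP/H_i$ is the quotient map.
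\begin{enumerate}
\item The map $h_i=F_i/H_i$ is equivalent to $f_i$.
\item If a cycle $O$ of $h_1$ is linked to a cycle $O'$ of $h_i$, then $\theta_1(p)\in O$ and $\theta_i(X(p))\in O'$ for some $p\in\PP$ and $X\in\Gamma^+$.
\item The order of $H_i$ is a number $e(f_i)$ depending only on $f_i$, and $e(\bar f_i)=e(f_i)$.
\item If $f_1$ is a polynomial, then $G$ is cyclic.
\end{enumerate}
\end{prop}

\begin{proof}
All fields below have transcendence degree one over $\C$, and all homomorphisms fix $\C$.

\emph{Step 1: models.} Let $\varphi$ be an automorphism of a field $L$. A \emph{model} of $(L,\varphi)$ is a finitely generated subfield $E$ with $\varphi E\subset E$ and $\bigcup_j\varphi^{-j}E=L$. If $E=\C(z)$ and $\varphi(z)=F(z)$, we call $F$ the map of the model.

If one model is rational, then every finitely generated subfield of $L$ is rational, by L\"uroth's theorem. In that case \emph{the maps of any two models $E,E'$ are equivalent}. Indeed, replacing $E'$ by some $\varphi^{-j}E'$, we may assume $E\subset E'$. The models $E_j=E\cdot\varphi^jE'$ descend from $E'$ to $E$ in finitely many steps, and $\varphi E_j\subset E_{j+1}\subset E_j$. Write $E_j=\C(s)$, $E_{j+1}=\C(U(s))$ and $\varphi(s)=V(U(s))$. The maps of these two models are $V\circ U$ and $U\circ V$.

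\emph{Step 2: cores.} Let $\varphi$ be an automorphism of a field $K$, and extend it to an algebraic closure. The \emph{core} $\hat K$ is the union of the finite extensions of $K$ which are periodic under $\varphi$. Each of these lies in a $\varphi$-invariant finite Galois extension. So $\hat K$ does not depend on how $\varphi$ was extended. It is also unchanged if we replace $\varphi$ by a positive power, or $K$ by a $\varphi$-invariant finite extension.

For a non-exceptional map $f$, let $K_f=\bigcup_j\C(x_j)$, where $x_0=x$ is a variable and $x_j=f(x_{j+1})$. Let $\varphi_f$ be the automorphism $x_j\mapsto f(x_j)$. We claim that \emph{$\hat K_f/K_f$ is finite and Galois, and $(\hat K_f,\varphi_f)$ has a rational model whose map is non-exceptional of degree $d$.}

Let $L=K_f(w)$ be an invariant finite Galois extension, with group $H$. For large $j$, the field $\C(x_j,w)$ contains $\varphi_f(w)$ and all conjugates of $w$. It is then a model of $L$ on which $H$ acts faithfully. By (F1) it is rational, and its map is non-exceptional of degree $d$. This map normalizes $H$, because $\varphi_f$ does. Thus $[L:K_f]\le(4d)^3$ by Lemma \ref{bound}. So there is a largest such $L$, and the claim follows.

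Put $e(f)=[\hat K_f:K_f]$. Clearly $e(\bar f)=e(f)$. Since the Galois group is finite, any two extensions of an automorphism of $K_f$ to $\hat K_f$ have the same $m$-th power for some $m\ge1$.

\emph{Step 3: periodic curves.} Let $C$ be a periodic curve for non-exceptional maps $(f,g)$, of period $N$. Its function field $\C(x,y)$ has the endomorphism $\psi:(x,y)\mapsto(f^N(x),g^N(y))$. Let $M=\bigcup_j\psi^{-j}\C(x,y)$ be the direct limit. It contains $K_f$ and $K_g$, on which $\psi$ acts as $\varphi_f^N$ and $\varphi_g^N$.

We have $[M:K_f]\le[\C(x,y):\C(x)]$, and similarly for $K_g$. By Step 2, the three fields have the same core. We obtain an isomorphism
\begin{equation}\label{iota}
\iota:\hat K_g\to\hat K_f,\qquad \iota\varphi_g^m\iota^{-1}=\varphi_f^m\ \text{ for some }m\geq1,
\end{equation}
such that $(x,\iota y)$ is a generic point of $C$.

Use such isomorphisms to identify all the $\hat K_{f_i}$ with one field $\hat K$. The automorphisms $\varphi_i=\varphi_{f_i}$ then have a common $m$-th power. Put $\varphi=\varphi_1$ and $H_i=\Gal(\hat K/K_{f_i})$. This gives (3). Fix a model $\C(z)$ of $(\hat K,\varphi)$, with map $F$.

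\emph{Step 4: the group.} Let $\cA_N$ be the centralizer of $\varphi^N$ in the automorphism group of $\hat K$. Let $\cA=\bigcup_{N\ge1}\cA_N$. This group contains all $\varphi_i$ and all $H_i$. An element of $\cA$ is determined by its value at $z$.

For $\gamma\in\cA$, put $\delta(\gamma)=[E':\gamma E]/[E':E]$, where $E,E'$ are finitely generated and $E'$ contains $E$ and $\gamma E$. This does not depend on the choices. It defines a homomorphism $\delta:\cA\to\Q_{>0}$ with $\delta(\varphi_i)=d$.

Let $\gamma\in\cA_N$. For large $j$ we have $\varphi^{Nj}\gamma(z)=X(z)$, where $X$ is a rational map commuting with $F^N$. By (F6), $\langle\varphi^N\rangle$ therefore has finite index in $\cA_N$. It follows that $G_N=\cA_N\cap\ker\delta$ is finite. It also follows that $\delta(\cA)$ consists of rational numbers which are rational powers of $d$, so it is cyclic.

The compositum of the fields $\gamma\,\C(z)$, $\gamma\in G_N$, is a model on which $G_N$ acts faithfully. Its map is equivalent to $F$ and normalizes $G_N$. By Lemma \ref{bound}, $|G_N|\le(4d)^3$. Hence $G=\ker\delta=\bigcup_N G_{N!}$ is finite, and $\cA=G\rtimes\langle\varrho\rangle$ for some $\varrho$ with $\delta(\varrho)>1$.

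\emph{Step 5: conclusion.} Let $\cA^+=\{\gamma:\delta(\gamma)\ge1\}$. Let $E$ be generated by the $\gamma(z)$ with $\gamma\in\cA^+$. Since $\gamma\varphi(z)=F(\gamma z)$, the finitely many $\gamma$ with $1\le\delta(\gamma)<d$ suffice. So $E=\C(s)$ for some $s$. It is a model for every $\varphi_i$, and is mapped into itself by $\cA^+$.

Write $\gamma(s)=X_\gamma(s)$. Then $\gamma\mapsto X_\gamma$ is injective on $\cA^+$ and reverses products. It turns $G$ and the $H_i$ into M\"obius groups. Put $R=X_\varrho$ and $F_i=X_{\varphi_i}$. The field $E^{H_i}=E\cap K_{f_i}=\C(\theta_i(s))$ is a model of $(K_{f_i},\varphi_i)$, with map $h_i$. So (1) follows from Step 1. Moreover $K_{h_i}=K_{f_i}$.

Let $C$ be a periodic curve for $(h_1,h_i)$ meeting $O\times O'$. By \eqref{iota} it has a generic point $(\theta_1(s),\gamma\theta_i(s))$ with $\gamma\in\cA$. Choose $j\geq0$ with $\gamma\varphi_i^j\in\cA^+$, and put $X=X_{\gamma\varphi_i^j}$. The curve $(\mathrm{id}\times h_i^j)(C)$ is the image of $(\theta_1,\theta_i\circ X)$, and it meets $O\times O'$. This proves (2).

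Finally, let $f_1$ be a polynomial. Since $F_1$ is semiconjugate onto $f_1$, it has a point with finite backward orbit. It has only one, since it is non-exceptional. The group $G$ commutes with an iterate of $F_1$, so it fixes that point. Hence $G$ is cyclic.
\end{proof}

\section{The Gassmann condition}

Keep the notation of Proposition \ref{cover}. The group $\Gamma$ acts on the set $P$ of periodic points of $R$, because $\Gamma^+$ commutes with an iterate of $R$, and $R$ is bijective on $P$. The set $P$ is also the set of periodic points of each $F_i$.

Let $O$ be an $n$-cycle of $h_i$. The map $F_i$ sends $H_i$-orbits onto $H_i$-orbits, so it permutes the finite set $\theta_i^{-1}(O)$. This set is thus contained in $P$, and is a single orbit of $\langle H_i,F_i\rangle$.

For large $n$, its points have trivial stabilizer in $G$. Each of them is then fixed by exactly one element of $GR^{nj_0}$, and this element lies in $H_iF_i^n$. Its conjugacy class in $\Gamma$ depends only on $O$. We denote the class by $\Fr(O)$.

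\begin{lemma}\label{cheb}
For large $n$, linked $n$-cycles of $h_1$ and $h_i$ have the same class $\Fr$. Uniformly in the conjugacy class $\cC$ of $\Gamma$, the number of $n$-cycles of $h_i$ with $\Fr(O)=\cC$ is
\[
\frac{d^n}{n}\Big(\frac{|H_iF_i^n\cap\cC|}{|H_i|}+o(1)\Big).
\]
\end{lemma}

\begin{proof}
If $\gamma$ fixes $p\in P$, then $X\gamma X^{-1}$ fixes $X(p)$. So the first claim follows from Proposition \ref{cover}(2).

Each $\gamma\in H_iF_i^n$ has an iterate which is an iterate of $R$. By (F2), it has $d^n+O(1)$ distinct fixed points. All but $O(d^{n/2})$ of them lie above $n$-cycles of $h_i$. Above each $n$-cycle lie $n|H_i|$ points. This gives the count.
\end{proof}

Now let $f_1,f_2$ be isospectral, with $f_1$ non-exceptional. By (F2) and Theorem \ref{D} they are intertwined, so Proposition \ref{cover} applies. By Theorem \ref{D} and (F3), all but $o(d^n/n)$ of the $n$-cycles of $h_1$ and $h_2$ are matched in linked pairs. By Lemma \ref{cheb},
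\begin{equation}\label{gass}
\frac{|H_1F_1^n\cap\cC|}{|H_1|}=\frac{|H_2F_2^n\cap\cC|}{|H_2|}\qquad\text{for every conjugacy class }\cC
\end{equation}
when $n$ is large, because both sides lie in $|G|^{-1}\Z$. Since $F_1^N=F_2^N$ is central for some $N\geq1$, \eqref{gass} holds for all $n\ge0$.

Note that \emph{conjugating $(H_i,F_i)$ in $\Gamma$ does not change the equivalence class of $F_i/H_i$}. This is clear for conjugation by $G$. For conjugation by $R$, write $F_i=V\circ R$ with $V\in\Gamma^+$, and put $H'=RH_iR^{-1}$. Then $R$ and $V$ descend to maps $\PP/H_i\to\PP/H'\to\PP/H_i$. Their two compositions are $F_i/H_i$ and $(RF_iR^{-1})/H'$. The same argument, with trivial subgroup, shows that conjugate elements of $GR^{j_0}$ are equivalent maps.

\begin{prop}\label{groups}
Assume \eqref{gass} for $n=0$ and $n=1$. Then $h_1\sim h_2$, or, up to equivalence and order, the pair $h_1,h_2$ is of type {\rm(II)} or {\rm(III)}, or of type {\rm(I)} with the condition $F'(1)=0$ omitted. If $G$ is cyclic, then $h_1\sim h_2$.
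\end{prop}

\begin{proof}
Taking $n=0$ and $\cC=\{1\}$ gives $|H_1|=|H_2|$. So $H_1$ and $H_2$ meet each conjugacy class in the same number of elements, and so do $H_1F_1$ and $H_2F_2$.

If $H_1$ is normal in $\Gamma$, then $H_2=H_1$, and $F_2$ is conjugate to an element of $H_1F_1$. Hence $h_1\sim h_2$. This covers cyclic $G$. From now on assume that $H_1$ is not normal.

\emph{Case 1: $G$ is dihedral, possibly of order $4$, and has a cyclic subgroup $Z$ of index $2$ which is normal in $\Gamma$.} The groups $H_1\cap Z$ and $H_2\cap Z$ have the same order, so they are the same normal subgroup $Z_0$ of $\Gamma$. Passing to $\PP/Z_0$ and $\Gamma/Z_0$ preserves the maps $h_i$ and condition \eqref{gass}. So we may assume $Z_0=1$.

Each $H_i$ is then generated by an involution outside $Z$, and these two involutions are conjugate. We may thus assume $H_1=H_2=\langle s\rangle$. Both $F_i$ commute with $s$. Replacing $F_2$ by $sF_2$ if necessary, we have $F_2=cF_1$ with $c\in Z$. Since $s$ inverts $Z$ and commutes with $c$, we get $c^2=1$.

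If $c=1$, then $h_1=h_2$. Otherwise $c$ is the unique involution of $Z$, so it is central in $\Gamma$. Choose a coordinate in which $c=-z$ and $s=1/z$. The group $\Gamma/Z$ is abelian, so conjugate elements are congruent modulo $Z$. Hence $F_1$ is conjugate to $cF_1$, and $sF_1$ to $csF_1$. This is type (I), without the condition on $F'(1)$.

\emph{Case 2: the remaining groups.} Either $G$ is $A_4$, $S_4$ or $A_5$, or $G$ is the Klein four-group and $R$ acts on it with order $3$. Put $m=5$ if $G=A_5$, and $m=4$ otherwise. There is a homomorphism $\pi:\Gamma\to S_m$ which is injective on $G$ and whose image contains $A_m$. For $A_4,S_4,A_5$, it is the conjugation action $\Gamma\to\operatorname{Aut}G=S_m$. For the four-group, send $R$ to a suitable $3$-cycle. We identify $G$ with its image. Note that $\pi$ is injective on $GR^{j_0}$.

The groups $H_1,H_2$ contain the same number of elements of each cycle type. By the lists of subgroups of $S_4$ and $A_5$, they are conjugate under $A_m$. So we may assume $H_1=H_2=H$. Let $N$ be its normalizer in $S_m$.

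The cosets $\pi(HF_1),\pi(HF_2)\in N/H$ also contain the same number of elements of each cycle type. If they are equal, then $h_1=h_2$. Assume that they differ. Then neither contains the identity, so $|N/H|\ge3$. For a non-normal subgroup $H$ of $S_4$ or $A_5$, this leaves four possibilities.

\begin{itemize}
\item $H=\langle(12)(34)\rangle$ and $|N|=8$. The three nontrivial cosets consist of transpositions, of double transpositions, and of $4$-cycles, respectively. So this case does not occur.
\item $m=5$, $H=\langle(123)\rangle$ and $N=S_3\times S_2$. One nontrivial coset consists of transpositions, one consists of double transpositions, and one contains elements of order $6$. So this case does not occur.
\item $m=5$, $|H|=4$ and $N=S_4$. The two cosets have the same parity, so they are conjugate in $N/H\cong S_3$. If $\pi(\Gamma)=S_5$, we get $h_1\sim h_2$. Otherwise they are the two cosets $H\tau,H\tau^{-1}$ of $3$-cycles. The element $F\in GR^{j_0}$ with $\pi(F)=1$ commutes with $G$. This is type (II).
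\item $m=5$, $|H|=5$ and $N/H\cong\Z/4$. One nontrivial coset consists of involutions, and the other two consist of $4$-cycles. Our cosets must be the latter two. They act on $H$ by $\gamma\mapsto\gamma^{2}$ and $\gamma\mapsto\gamma^{-2}$, and they differ by an involution of $N_G(H)$. This is type (III).\qedhere
\end{itemize}
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

For a rational map $X$ of degree at least $2$, let $m(X)=\sum_{X(p)=p}[X'(p)]$. The sum is over distinct fixed points, and $[\lambda]$ is the unit mass at $\lambda\in\C$. Multiple fixed points have multiplier $1$. So two maps $f,g$ of the same degree are isospectral exactly when $m(f^n)$ and $m(g^n)$ agree on $\C\setminus\{1\}$ for all $n$.

Let $F$ normalize $H$, and put $h=F/H$. For $w\in\PP/H$, let $e_w$ be the order of the stabilizer of a point above $w$. Call $w$ a \emph{cone point} if $e_w>1$. Then
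\begin{equation}\label{avg}
\frac1{|H|}\sum_{\gamma\in H}m(\gamma\circ F^n)=\sum_{h^n(w)=w}\ \frac1{e_w}\sum_{\xi^{e_w}=(h^n)'(w)}[\xi],
\end{equation}
where the roots $\xi$ are counted with multiplicity. Indeed, there are $|H|/e_w$ points above a fixed point $w$ of $h^n$. Each is fixed by $e_w$ of the maps $\gamma\circ F^n$. In local coordinates in which the quotient map is $z^{e_w}$, their multipliers are the $e_w$-th roots of $(h^n)'(w)$.

In particular, the right side of \eqref{avg} equals $m(h^n)$ if every cone point fixed by $h^n$ has multiplier $0$.

\begin{proof}[Proof of Theorem \ref{A}]
We first examine the three types. Put $h_i=F_i/H$.

\emph{Type} (I). At first we do not assume $F'(1)=0$. We have $h_1^2=h_2^2$. For odd $n$,
\[
HF_1^n=\{F^n,(1/F)^n\},\qquad HF_2^n=\{(-F)^n,(-1/F)^n\},
\]
where all powers are iterates. By (F3), the left side of \eqref{avg} is the same for $F_1$ and $F_2$.

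The cone points are the images of $\pm1$. Exchanging $F$ and $-F$ if necessary, we may assume that $F$ fixes $1$ and $-1$, with common multiplier $\xi$. Then $h_1$ fixes both cone points, with multiplier $\xi^2$, and $h_2$ exchanges them. If $\xi=0$, the maps are therefore isospectral.

Conversely, \eqref{avg} for $n=1$ gives $m(h_2)-m(h_1)=[\xi]+[-\xi]-2[\xi^2]$. If the maps are isospectral, this measure of total mass zero is supported at $1$. So it vanishes, and $\xi=0$.

\emph{Type} (II). Here $h_1^3=h_2^3$. Let $3\nmid n$. Every element of $HF_1^n\cup HF_2^n$ has the form $\gamma\circ F^n$ with $\gamma\in G$ of order $3$. These maps are all conjugate, because the $3$-cycles form one conjugacy class of $A_5$.

The map $F/H$ fixes the three cone points, since $F$ commutes with each involution of $H$. The element $\tau$ permutes them cyclically. So $h_i^n$ fixes no cone point, and \eqref{avg} gives $m(h_1^n)=m(h_2^n)$.

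\emph{Type} (III). Here $h_1^2=h_2^2$. Let $n$ be odd. Every element of $HF_1^n\cup HF_2^n$ acts on $G$ as conjugation by a $4$-cycle of $S_5$. An element of $GF^n$ is determined by its action on $G$, and all $4$-cycles are conjugate under $A_5$. So these maps are all conjugate.

The map $F$ preserves the pair of fixed points of $H$. Differentiating $F\circ\gamma=\gamma^2\circ F$ shows that both are critical. Again \eqref{avg} gives $m(h_1^n)=m(h_2^n)$.

\smallskip
With (F3), this proves the ``if'' part. If $f$ or $g$ is non-exceptional, the ``only if'' part follows from Proposition \ref{groups} and the converse just proved for type (I).

Suppose that both are exceptional and one is not Latt\`es. Then both have a cycle of multiplier $0$, so neither is Latt\`es. The maps $z^d$, $z^{-d}$ and $\pm T_d$ have $2$, $0$ and $1$ critical fixed points, respectively. For even $d$, the maps $\pm T_d$ are conjugate. For odd $d$, only $T_d$ has a fixed point with multiplier of modulus $d^2$. So $f$ and $g$ are conjugate. This paragraph used only the length spectrum.

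The last assertion of the theorem follows because equivalent maps have equivalent iterates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) The exceptional case was just treated. Otherwise $G$ is cyclic by Proposition \ref{cover}(4), and Proposition \ref{groups} applies.

\smallskip
(2) In each type, some iterate of $F$ commutes with $-z$ and $1/z$ in a suitable coordinate. Such a map permutes $\{0,\infty\}$ with odd local degrees, and its other zeros come in pairs $\pm z$. So $d$ is odd.

In types (II) and (III), the critical divisor of $F$ is invariant under $G$. Hence $2d-2\ge12$.

Consider type (I) with $d\in\{3,5\}$, where equivalence is conjugacy. We may assume that $F$ fixes $\pm1$. The local degrees there are odd, hence at least $3$. Since $-F$ exchanges $\pm1$ and is conjugate to $F$, it fixes two further points of local degree at least $3$. So $d=5$, these four points are all the critical points, and $F$ exchanges the two further points. These two form a set invariant under $-z$ and $1/z$, on which $F$ and $-F$ differ, so they are $\pm i$. Then $1/F$ fixes four critical points and $-1/F$ fixes none. This contradicts $1/F\sim-1/F$.

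\smallskip
(3) All our examples have prime degree, so equivalence is conjugacy. They have periodic critical points, so they are not Latt\`es.

\emph{Type} (III). Put $\varepsilon=e^{2\pi i/5}$ and $b=(\sqrt5-1)/2$. Klein's icosahedral group \cite{K} is generated by $\varepsilon z$, $\tau(z)=-1/z$ and $\beta(z)=(b-z)/(bz+1)$. Take the map given by the classical covariant of degree $7$,
\[
F(z)=z^2\,\frac{z^5-7}{7z^5+1}.
\]
Substitution gives $F(\varepsilon z)=\varepsilon^2F(z)$, $F\circ\tau=\tau\circ F$ and $F\circ\beta=\tau\circ\beta\circ F$. So we have data of type (III), with $H=\langle\varepsilon z\rangle$. In the coordinate $w=z^5$, the two quotients are the stated maps $f$ and $g$. We have
\[
\frac{f'(w)}{f(w)}=\frac{14(w^2+11w-1)}{w(w-7)(7w+1)} .
\]
Thus, for both maps, the points of local degree $5$ are $7$ and $-1/7$, and their images form the set $\{0,\infty\}$. The map $f$ fixes $0$ and $\infty$, while $g$ exchanges them. So $f$ and $g$ are not conjugate.

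\emph{Type} (I). Take $F(z)=z^3(5z^8+11)/(11z^8+5)$. It commutes with $1/z$, and $F(\zeta z)=\zeta^3F(z)$ when $\zeta^8=1$. So rotation by $i$ conjugates $F$ to $-F$, and rotation by $e^{\pi i/4}$ conjugates $1/F$ to $-1/F$. Also
\[
F'(z)=165z^2(z^8-1)^2/(11z^8+5)^2 .
\]
So $F'(1)=0$, and all local degrees of $F$ are odd. For both quotients, the cone points are therefore exactly the images of the points of even local degree. One quotient fixes them and the other exchanges them. So the quotients are not conjugate.

\emph{Type} (II). Let $F$ be the map of degree $11$ commuting with $G$ that was used by Doyle and McMullen \cite{DM}. Its critical points form the $G$-orbit of size $20$, which $F$ permutes. For both quotients, the cone points are then the only points with more than one critical preimage.

A conjugacy between the quotients would therefore lift to a M\"obius map $\beta$ normalizing $H$, with $\beta\tau F\beta^{-1}\in H\tau^{-1}F$. This $\beta$ preserves the critical set of $F$. Since $G$ is a maximal finite M\"obius group, $\beta\in G$. Then $\beta\tau\beta^{-1}\in H\tau^{-1}$, which is impossible because $N_G(H)/H\cong\Z/3$.
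\end{proof}

\section{Proof of Theorem \ref{C}}

Let $f$ be non-exceptional, with the same length spectrum as $g$. By (F2) and Theorem \ref{D}(2), $f$ is intertwined with $g$ or with $\bar g$. In particular $g$ is non-exceptional. Apply Proposition \ref{cover} to the list consisting of $f_1=f$ and those of $g,\bar g$ which are intertwined with $f$.

By Theorem \ref{D}(2), (F3) and Lemma \ref{cheb}, for large $n$,
\begin{equation}\label{weak}
\text{every conjugacy class meeting $H_1F_1^n$ meets $H_iF_i^n$ for some $i\ne1$.}
\end{equation}
As with \eqref{gass}, this extends to all $n\ge0$.

\smallskip
(1) The case where both polynomials are exceptional was treated in the proof of Theorem \ref{A}. Otherwise neither is exceptional, and by symmetry we may assume $e(f)\ge e(g)$. The group $G$ is cyclic. By \eqref{weak} for $n=0$, a generator of $H_1$ is conjugate into some $H_i$ with $i\neq1$. So $e(f)=e(g)=e(\bar g)$, and all the $H_i$ are the same normal subgroup of $\Gamma$. By \eqref{weak} for $n=1$, we get $h_1\sim h_i$ for some $i\ne1$. Thus $f\sim g$ or $f\sim\bar g$.

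\smallskip
(2) Let $\Sigma\subset\mathcal M_d$ be the set of classes of non-exceptional maps $F$ which normalize a nontrivial finite M\"obius group. By Lemma \ref{bound}, there is $N=N(d)$ such that $F^N$ has a nontrivial automorphism for all such $F$.

Having a nontrivial automorphism is a closed condition. The iterates of $z^d+1$ do not satisfy it: an automorphism would fix $\infty$, would have the form $az$ because the iterate is centered, and would have $a=1$ because the constant term is nonzero. So $\dim\Sigma<2d-2$.

Let $\Sigma'$ be the set of classes of all quotients $F/H$ with $[F]\in\Sigma$, where $H=1$ is allowed. By Lemma \ref{bound}, only finitely many conjugacy classes of groups occur, so $\Sigma$ and $\Sigma'$ are constructible. By the same lemma, each $F$ has finitely many quotients. So $\dim\Sigma'<2d-2$.

Compositions of maps of degrees $a,b\ge2$ with $ab=d$ fill a set of dimension at most $2a+2b-4<2d-2$. Exceptional maps fill a set of dimension at most $1$. Let $E_d$ be the Zariski closure of the union of these sets and $\Sigma'$. It is a proper subset of $\mathcal M_d$, stable under complex conjugation.

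Let $[f]\notin E_d$. Then $f$ is non-exceptional and indecomposable, so it is conjugate to $F_1/H_1$. Since $[f]\notin\Sigma'$, the group $G$ is trivial. Hence $h_1=R^{j_0}=h_2$. So $g$ or $\bar g$ is equivalent to $f$, and therefore conjugate to $f$.\qed

\end{document}
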